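\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\state}[2]{\medskip\par\noindent{\bf #1} {\it #2}\par\medskip}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathcal C}
\newcommand{\FF}{\mathcal F}
\newcommand{\TT}{\mathcal T}
\newcommand{\MCG}{\mathcal{MCG}}
\newcommand{\PML}{\mathcal{PML}}
\newcommand{\asdim}{\operatorname{asdim}}
\newcommand{\ep}{\epsilon}

\begin{document}

\title{Flexibility of the Weil--Petersson metric in complexity two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Teichm\"uller spaces of the five-punctured sphere and
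the twice-punctured torus, with the Weil--Petersson metric, are not
quasi-isometrically rigid. Their quasi-isometries act transitively on
$n$-tuples of distinct boundary points for every $n$, and both spaces
are quasi-isometric to a Fuchsian building of countably infinite
thickness. These results follow from a uniqueness theorem: up to
quasi-isometry there is only one hyperbolic graph of asymptotic
dimension at most two in which paths can be pushed uniformly off finite
sets. Its proof gives a quasisymmetric counterpart of the topological
characterization of the N\"obeling curve.
\end{abstract}

\maketitle

The rank theorems of Behrstock--Minsky \cite{BM}, for the mapping class
group and for the Weil--Petersson metric, belong to a program whose aim
is to find all quasi-isometries of the spaces attached to a surface $S$
of finite type. For surfaces of complexity $3g-3+p\ge2$ the answer has
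repeatedly been that such a space is \emph{rigid}: its quasi-isometries
are, up to bounded distance, the ones that come from mapping classes.
With minor adjustments for a few small surfaces, this holds for the
mapping class group \cite{BKMM,Ham}, the curve graph \cite{RS}, and the
Teichm\"uller metric \cite{EMR,BoT}. Bowditch \cite{BoWP} proved it for
the Weil--Petersson metric on all but finitely many surfaces, and left
the others open.

We settle the first of the remaining cases, and find that rigidity
fails. Let $\TT(S)$ denote Teichm\"uller space with the Weil--Petersson
metric. In complexity two it is Gromov hyperbolic, by Brock--Farb
\cite{BrF}.

\state{Flexibility Theorem.}{Let $S$ be the five-punctured sphere or the
twice-punctured torus. Given two $n$-tuples of distinct points in the
Gromov boundary of $\TT(S)$, there is a quasi-isometry of $\TT(S)$
taking the first to the second. In particular $\TT(S)$ is not
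quasi-isometrically rigid.}

For example, a quasi-isometry can carry the axis of a pseudo-Anosov map
into a bounded neighborhood of the stratum where one curve is pinched.
So the large-scale geometry of $\TT(S)$ does not see the curves on $S$,
although the curve graph and the mapping class group of the same surface
are rigid.

We can also identify the quasi-isometry type. For $p\ge5$ let $\Delta_p$
be the right-angled Fuchsian building whose chambers are regular
hyperbolic $p$-gons and in which each edge lies in a countable infinity
of chambers.

\state{Model Theorem.}{For $S$ as above, $\TT(S)$ is quasi-isometric to
$\Delta_p$ for every $p\ge5$.}

In contrast, Fuchsian buildings of finite thickness are rigid, and
quasi-isometric ones are isomorphic, by Bourdon--Pajot \cite{BP} and Xie
\cite{Xie}.

Both theorems come from a general classification. Roughly, a hyperbolic
graph is \emph{roomy} if any path can be pushed a given distance
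outward, away from any finite set, with a stretch that does not depend
on the set (Definition \ref{roomy}).

\state{Uniqueness Theorem.}{Any two roomy hyperbolic graphs of
asymptotic dimension at most two are quasi-isometric. The quasi-isometry
can be chosen to take any given $n$-tuple of distinct boundary points of
the first to any given such $n$-tuple of the second.}

The proof takes place in the boundary, and uses two properties of a
metric space $Z$. An \emph{$r$-chain} is a finite sequence in which
consecutive points are at distance at most $r$. We ask for constants
$C\ge1$ and $0<\theta\le1$ such that:
\begin{itemize}
\item[(Z1)] For all $z,z'\in Z$ and every compact $K\subset Z$, there is
a path $\gamma\colon[0,1]\to Z$ from $z$ to $z'$ with
\[
d(\gamma(s),\gamma(t))\le C\,d(z,z')\,|s-t|^\theta,\qquad
d(\gamma(t),K)\ge d(\gamma(t),\{z,z'\})/C .
\]
\item[(Z2)] For every $r>0$ there is a $2$-coloring of $Z$ in which
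monochromatic $r$-chains have diameter at most $Cr$.
\end{itemize}

\state{Uniformization Theorem.}{Any two complete, separable, bounded
metric spaces which have more than one point and satisfy {\rm(Z1)} and
{\rm(Z2)} are quasisymmetrically equivalent.}

The closest earlier result is topological. Kawamura--Levin--Tymchatyn
\cite{KLT} characterized the N\"obeling curve by dimension, local
connectivity and a general position property, and Hensel--Przytycki
\cite{HP} used this to identify the boundary of the curve graph of the
five-punctured sphere. The rigidity of that graph shows that a
topological identification gives no quasi-isometries by itself. Our
back-and-forth argument with monotone maps of graphs is modeled on the
treatment of the Menger curve by Panagiotopoulos--Solecki \cite{PS}.
Matching pieces of unequal sizes is an idea from the uniformization of
arcs and trees \cite{TV,BoM}.

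Our methods do not decide the other cases left open in \cite{BoWP},
among them those of complexity three.

\subsection*{Outline of the proof}
Notation and quoted results are collected in \S\ref{background}. Section
\ref{boundaries} shows that the boundary of a roomy graph of asymptotic
dimension at most two satisfies (Z1) and (Z2).

To compare two such boundaries we partition them in matching ways,
refining each in turn and copying the refinement to the other. Copying
makes the pieces longer and thinner. Done naively, it loses a factor at
each stage and does not yield a quasi-isometry. The main technical
result, Theorem \ref{realization} in Section \ref{realizing}, limits the
loss. It allows the scale to vary from point to point, and it copies a
refinement of any complexity $k$ so that the length $R$ of a piece
becomes at most $ER+2F(k)$, where $E$ \emph{does not depend on $k$}. A
refinement of complexity $k$ can divide lengths by a factor proportional
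to $k$. So for large $k$ the lengths stay bounded, and Section
\ref{uniqueness} deduces the Uniqueness and Uniformization Theorems.

Section \ref{teich} verifies the hypotheses for the pants graph and for
the buildings. The dimension bound comes from the Birman exact sequence,
and roominess from Dehn twists.

\section{Background}\label{background}

\subsection{Hyperbolic spaces}
Graphs are simplicial and countable, and are connected unless we say
otherwise. Edges have length one, and we identify a graph with its
realization.

Let $X$ be a geodesic hyperbolic space with basepoint $o$; see \cite{BuS}
for the following facts. Write $|x|=d_X(o,x)$, and $(x\cdot y)_p$ for the
Gromov product, omitting $p$ if $p=o$. The boundary $Z=\partial X$ has a
complete bounded metric $d$ comparable to $a^{-(z\cdot z')}$, for some
$a>1$. It is separable if $X$ is a countable graph. For each $z\in Z$
fix a ray $t\mapsto z(t)$ from $o$ to $z$ which preserves distances up
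to a uniform additive error. There is a constant $c$ such that
\begin{equation}\label{rays}
\begin{gathered}
d(z,z')\le a^{-t}\ \Longrightarrow\ d_X(z(s),z'(s))\le c
\ \text{ for } s\le t,\\
d(z,z')\le c\,a^{\,d_X(z(s),z'(t))-t}\ \text{ for all } s,t.
\end{gathered}
\end{equation}
We call $X$ \emph{visual} if $Z$ has at least two points and each
$x\in X$ is uniformly close to the ray to some point $\zeta(x)\in Z$.
The second condition follows from the first if the isometry group of $X$
acts coboundedly.

\subsection{Dimension}\label{dim background}
A coloring of a metric space has \emph{control $(r,R)$} if monochromatic
$r$-chains have diameter at most $R$. A space has $\asdim\le n$ if for
every $r$ it has an $(n+1)$-coloring with control $(r,R)$ for some $R$.

A \emph{cluster} of such a coloring is a maximal set of points linked by
monochromatic $r$-chains. Normalizing the functions
$\max\{0,r/2-d(\cdot,U)\}$, where $U$ runs over the clusters, gives a
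partition of unity. It has at most $n+1$ nonzero terms at each point,
and its Lipschitz constant is bounded in terms of $n$ and $r$.

\begin{theorem}[Bell--Dranishnikov \cite{BD}]\label{hurewicz}
Let $X\to Y$ be a Lipschitz map from a geodesic space to a metric space.
Suppose that for each $R$ the preimages of the $R$-balls have
$\asdim\le n$ uniformly. Then $\asdim X\le\asdim Y+n$.
\end{theorem}

\subsection{The pants graph}\label{pants background}
By Brock \cite{Br}, $\TT(S)$ is quasi-isometric to the pants graph of
$S$. The two surfaces of complexity two have isomorphic pants graphs
(see \cite{Mar}), so we take $S$ to be the five-punctured sphere. Let
$X$ be its pants graph, which is hyperbolic \cite{BrF}.

A vertex of $X$ is a pair of disjoint curves. Each curve $\alpha$ bounds
a twice-punctured disk on one side and a four-holed sphere $Y_\alpha$ on
the other. The vertices containing $\alpha$ span a Farey graph
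$\FF_\alpha$, a copy of the curve graph $\CC(Y_\alpha)$. For $W=S$ or
$W=Y_\alpha$, subsurface projection is a coarsely Lipschitz map
$\pi_W\colon X\to\CC(W)$. We regard $\pi_{Y_\alpha}$ as a map
$\pi_\alpha\colon X\to\FF_\alpha$. The following facts hold with a
uniform constant $M$.

\begin{itemize}
\item[(P1)] If $P=\{\alpha,\beta\}$ and $y\in X$, then $\pi_\alpha(y)$ or
$\pi_\beta(y)$ is within $M$ of $P$. This is Behrstock's inequality
\cite{Be} for $Y_\alpha$ and $Y_\beta$.
\item[(P2)] Given markings with bases $x$ and $y$, a hierarchy path
between them gives a uniform quasi-geodesic in $X$ from $x$ to $y$. Its
image in each $\CC(W)$ stays within $M$ of a geodesic from $\pi_W(x)$ to
$\pi_W(y)$. If the markings are more than $M$ apart in the annular
complex of $\alpha$, then the path contains a vertex of $\FF_\alpha$
within $M$ of $\pi_\alpha(y)$. See \cite[Lemma 6.2 and \S8]{MM}.
\item[(P3)] A measured lamination $\lambda$ which is not a multicurve
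has a minimal component filling $W=S$ or some $W=Y_\alpha$. If a
sequence of curves converges to $\lambda$ in $\PML(S)$, then its
projection to $\CC(W)$ converges to the boundary point given by that
component. See \cite{Kl,HamB}.
\end{itemize}

\section{Roomy graphs and their boundaries}\label{boundaries}

\begin{definition}\label{roomy}
A visual hyperbolic graph $X$ is \emph{roomy} if there is a constant
$C_0$ such that for every $m$ there is an $L$ with the following
property. Given an edge path $(x_t)_{t\in\Z}$ and finite sets $E_t$ of
vertices, there is an edge path which is a concatenation of paths $p_t$
of length at most $L$, such that every vertex $y$ of $p_t$ satisfies
\[
d_X(x_t,y)\ge m\qquad\text{and}\qquad (e\cdot y)_{x_t}\le C_0
\ \text{ for all } e\in E_t .
\]
\end{definition}

In this section the constants implicit in $\lesssim$ and $O(1)$ depend
only on $X$, and $Z=\partial X$.

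\begin{proposition}\label{arcs}
If $X$ is roomy then $Z$ satisfies {\rm(Z1)}.
\end{proposition}

\begin{proof}
We always put $o$ in $E_t$. Then a vertex $y$ of $p_t$ has
$|y|\ge|x_t|+m-2C_0$ and $(x_t\cdot y)\ge|x_t|-C_0$. So if $y'$ is the
next vertex,
\begin{equation}\label{pushed}
d(\zeta(y),\zeta(y'))\lesssim a^{-|x_t|-m},\qquad
d(\zeta(y),\zeta(x_t))\lesssim a^{-|x_t|}.
\end{equation}
Let $z\ne z'$ and $n=(z\cdot z')$.

Suppose first that $K$ is empty. Take $(x_t)$ to contain a geodesic from
near $z(n+m)$ to near $z'(n+m)$. This geodesic has length $2m+O(1)$, and
$|x_t|\ge n-O(1)$ along it. By \eqref{pushed}, the corresponding points
$\zeta(y)$ form a chain from $z$ to $z'$ with steps $\lesssim a^{-n-m}$.
Fixing $m$ large, we see that any $z,z'$ are joined by a
$d(z,z')/2$-chain with a bounded number of steps. Iterating this and
using completeness gives a path with the required H\"older bound.

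For general $K$, let $(x_t)$ be a uniform quasi-geodesic from $z$ to
$z'$. Then $\zeta(x_t)$ is at distance $\lesssim a^{-|x_t|}$ from $z$ or
$z'$. Take a finite $a^{-|x_t|-m}$-net in $K$, and for each point $\xi$
of it put a vertex nearest to $\xi(|x_t|+m)$ in $E_t$. If $e$ is such a
vertex and $y\in p_t$, the inequality $(e\cdot y)_{x_t}\le C_0$ gives
$(e\cdot y)\le|x_t|+C_0$. For $m$ large, hyperbolicity then gives
\[
d(\zeta(y),K)\gtrsim a^{-|x_t|},
\]
with a constant independent of $m$. Join consecutive points $\zeta(y)$
by the paths found above. By \eqref{pushed} we can fix $m$ so that these
paths also stay at distance $\gtrsim a^{-|x_t|}$ from $K$. They are at
distance $\lesssim a^{-|x_t|}$ from $\{z,z'\}$. The sum of the numbers
$a^{n-|x_t|}$ is bounded above and below. Traversing the part
corresponding to $p_t$ in time proportional to $a^{n-|x_t|}$ gives a
path as in (Z1).
\end{proof}

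The next statement is a metric version of the fact that a product with
an interval has larger dimension than the space itself.

\begin{proposition}\label{dimension}
If $X$ is a hyperbolic graph with $\asdim X\le2$, then $Z$ satisfies
{\rm(Z2)}.
\end{proposition}

\begin{proof}
Fix a $3$-coloring of $X$ with control $(r_0,R_0)$, where $r_0$ is large
compared with the constants in \S1.1. Given $n\ge0$, color $z\in Z$ with
the color of $z(n)$, and let $Z_1,Z_2,Z_3$ be the color classes. By
\eqref{rays}, $a^{-n}$-chains in $Z_i$ have diameter $\lesssim a^{-n}$.

Let $\Delta\subset\mathbb C$ be an equilateral triangle with center $0$
and inradius $1$. Define $F\colon Z\to\Delta$ by barycentric coordinates
proportional to $\max\{0,a^{-n}/4-d(\cdot,Z_i)\}$. From now on,
``Lipschitz'' refers to the metric $a^nd$ on $Z$, and to a constant
depending only on $X$. Thus $F$ is Lipschitz. We claim that there is a
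Lipschitz map $G\colon Z\to S^1$ equal to $F/|F|$ wherever $|F|\ge1$.

Put $\hat F(z,t)=(F(z),t)\in\R^3$. Color $(z,t)\in Z\times[-2,2]$ with
the color of $z(n+L(t+3))$. If $L$ is a large constant and $\ep$ a small
one, then by \eqref{rays} the $\hat F$-image of each monochromatic
$\ep$-chain has diameter at most $1/100$. Fix a finite $1/100$-dense set
in $\Delta\times[-2,2]$ such that the convex hull of any three of its
points misses $0$. Assign to each cluster a point of this set near its
image, and average with the partition of unity of
\S\ref{dim background}. This gives a Lipschitz map within $1/10$ of
$\hat F$ which stays a definite distance from $0$. Interpolate linearly
between this map, where $|\hat F|\le1/2$, and $\hat F$ itself, where
$|\hat F|\ge1$. We get a Lipschitz map $\Psi$ with $|\Psi|\gtrsim1$.
Extend it by $\hat F$ for $|t|\ge2$.

For each $z$, the path $t\mapsto\Psi(z,t)/|\Psi(z,t)|$ runs from the
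south pole of $S^2$ to the north pole. Together with the meridian of
longitude zero it bounds a signed area $A(z)\in\R/4\pi\Z$. The paths
have bounded length and depend on $z$ in a Lipschitz way, so $A$ is
Lipschitz. If $|F(z)|\ge1$, the path is the meridian of longitude
$\arg F(z)$, and with a suitable orientation $A(z)=2\arg F(z)$. So
$G=e^{iA/2}$ proves the claim.

Projecting $G$ radially gives a Lipschitz map
$F'\colon Z\to\partial\Delta$ which agrees with $F$ on
$F^{-1}(\partial\Delta)$. Hence each barycentric coordinate of $F'$
vanishes wherever that of $F$ does. Divide $\partial\Delta$ into six
arcs, centered at the vertices and the midpoints of the sides. Color
them alternately with two colors, and pull the coloring back by $F'$.
For a small constant $\ep'$, a monochromatic $\ep'a^{-n}$-chain maps
into one arc. It therefore lies within $a^{-n}/4$ of one set $Z_i$, and
has diameter $\lesssim a^{-n}$.
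\end{proof}

\section{Realizing graphs in the boundary}\label{realizing}

Throughout this section $Z$ is a separable metric space of diameter one
satisfying (Z1) and (Z2), and $V\subset Z$ is a countable dense set. A
constant is \emph{universal} if it depends only on $C$ and $\theta$.

\subsection{Scales}
Put $\kappa=1/(100C)$. A \emph{scale} is a $\kappa$-Lipschitz function
$\rho\colon Z\to(0,1/4]$ which is bounded away from zero. Following
\cite{GO}, set
\[
d_\rho(z,z')=\log_2\Bigl(1+\frac{d(z,z')}{\min\{\rho(z),\rho(z')\}}\Bigr).
\]
Let $G_\rho$ be the graph with vertex set $V$ in which distinct points
$z,z'$ are adjacent if $d_\rho(z,z')<1$. By (Z1) it is connected and has
finite diameter.

\begin{lemma}\label{rescale}
The function $d_\rho$ is a metric, in which every point is at distance
one from some other point. With universal constants, it satisfies
{\rm(Z1)} for pairs at distance at most one, and {\rm(Z2)} for all $r$
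below a universal constant.
\end{lemma}

\begin{proof}
Suppose $\rho(x)\le\rho(z)$. Since $\rho(y)\le\rho(x)+d(x,y)$,
\[
\Bigl(1+\frac{d(x,y)}{\rho(x)}\Bigr)\Bigl(1+\frac{d(y,z)}{\rho(y)}\Bigr)
\ge1+\frac{d(x,y)+d(y,z)}{\rho(x)},
\]
which gives the triangle inequality. Points at distance one exist
because $Z$ is connected and $\rho\le1/4$.

If $d_\rho(z,z')\le1$, the path in (Z1) lies in the $d$-ball of radius
$C\rho(z)$ about $z$. On twice this ball $d_\rho$ is universally
comparable to $d/\rho(z)$, and points outside it are at a definite
$d_\rho$-distance from the path. This gives (Z1).

For (Z2), let $A_i=\{2^{-i-1}<\rho\le2^{-i}\}$. If $|i-j|\ge2$, then
$A_i$ and $A_j$ are more than one apart in $d_\rho$. Suppose
$r'=(4C+2)r\le1$. Applying (Z2) for $d$, color $A_i$ with
$d_\rho$-control $(r,4Cr)$ for $i$ even, and $(r',4Cr')$ for $i$ odd.
In a monochromatic $r$-chain, each run of points in even bands has
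diameter at most $4Cr$. The points in odd bands therefore form an
$r'$-chain, which lies in a single band. So the chain has diameter at
most $(4C+2)r'$.
\end{proof}

\subsection{Moving paths}
Fix a scale $\rho$. For the rest of the section, distances in $Z$ are
measured in $d_\rho$, and $C$ is enlarged to serve for this metric (we
do not change $\kappa$). A path as in (Z1) is a \emph{$K$-arc}, or
simply an \emph{arc} if $K=\emptyset$. By the triangle inequality, a
$K$-arc $\gamma$ from $z$ to $z'$ satisfies
\begin{equation}\label{avoid}
d(\gamma(t),K')\ge d(\{z,z'\},K')/(C+1)\qquad\text{for all }K'\subset K.
\end{equation}
A set is \emph{$s$-thin} if it meets each closed $s$-ball in a compact
set. The next two lemmas hold for a sufficiently large universal
constant $A\ge C$ and all $r\le A^{-2}$.

\begin{lemma}\label{push}
Let $K$ be $A^2r$-thin.
\begin{enumerate}
\item Every point $z$ is joined to a point at distance at least $r$ from
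$K$ by a path of diameter at most $Ar$ with universal H\"older constant.
This path stays at distance at least $\min\{r,d(z,K)\}/A$ from $K$.
\item Every $\theta$-H\"older path $\gamma$ is pointwise within $Ar$ of a
path $\gamma'$ at distance at least $r/A$ from $K$. Endpoints at
distance at least $r$ from $K$ need not be moved. The H\"older constant
of $\gamma'$ is bounded in terms of $r$ and that of $\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each application of (Z1) below concerns only the part of $K$ in a ball
of radius $A^2r$, which is compact. Take a $K$-arc from $z$ to a point
at distance one, and let $z^*$ be its first point at distance $Cr$ from
$z$. Then $d(z^*,K)\ge r$. A $K$-arc from $z$ to $z^*$ proves (1), by
\eqref{avoid}. For (2), subdivide $[0,1]$ evenly so that the subpaths
have diameter at most $r$. Replace each division point $z$ with
$d(z,K)<r$ by $z^*$, and join consecutive points by $K$-arcs.
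\end{proof}

\begin{lemma}\label{embed}
Let $T$ be a possibly disconnected graph, let $p\colon T\to Z$ be
$\theta$-H\"older with constant $N$ on each edge, and let $\eta>0$.
There is a map $g\colon T\to Z$ within $Ar$ of $p$ such that
\[
d(g(x),g(x'))<r/A\ \Longrightarrow\ d_T(x,x')\le\eta .
\]
On each edge, $g$ is $\theta$-H\"older with a constant bounded in terms
of $N$, $r$ and $\eta$. We may take $g=p$ on a finite set of vertices
whose images are at mutual distance at least one.
\end{lemma}

\begin{proof}
Subdivide the edges evenly so that each new edge has length at most
$\eta/2$ and image of diameter at most $r$. List the vertices and edges,
with the prescribed vertices first and each edge after its endpoints.
Define $g$ on them in order. At each stage the image $K$ built so far is
compact. Send a new vertex $v$ to a point within $Cr$ of $p(v)$ and at
distance at least $r$ from $K$, as in the last proof. Send a new edge to
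a $K$-arc.

Distinct vertices then have images at least $r$ apart. By \eqref{avoid},
an edge and a vertex not on it have images at least $r/(C+1)$ apart. By
\eqref{avoid} again, disjoint edges have images at least $r/(C+1)^2$
apart.
\end{proof}

\subsection{The realization theorem}
A \emph{map of graphs} sends vertices to vertices, and adjacent vertices
to adjacent or equal ones. It is \emph{$k$-monotone} if it is surjective
on vertices and on edges, and the preimage of each vertex spans a
connected subgraph of intrinsic diameter at most $k$.

\begin{theorem}\label{realization}
There is a universal constant $E$, and for each $k$ a constant
$F=F(k,C,\theta)$, with the following property. Let $\rho$ be a scale
and $\pi\colon B\to G_\rho$ a $k$-monotone map. Then there are a scale
$\rho'$ with $\rho/F\le\rho'\le\rho/2$, and an $F$-monotone map
$\chi\colon G_{\rho'}\to B$, such that:
\begin{enumerate}
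\item For each $z\in V$, the vertices $z$ and $\pi\chi(z)$ are within
$F$ in $G_\rho$.
\item For each edge path $w_0,\dots,w_n$ in $B$, there is an edge path
of length at most $En$ in $G_{\rho'}$, from $\chi^{-1}(w_0)$ to
$\chi^{-1}(w_n)$, whose vertices map into $\{w_0,\dots,w_n\}$.
\item Given finitely many vertices $b_i$ of $B$ whose images
$z_i=\pi(b_i)$ are distinct and pairwise nonadjacent, we may arrange
that $\chi(z_i)=b_i$.
\end{enumerate}
\end{theorem}

\begin{proof}
A constant is \emph{controlled} if it is bounded above and below in
terms of $k,C,\theta$. A path is \emph{tame} if it is $\theta$-H\"older
with controlled constant. A concatenation of a controlled number of tame
paths is tame. Put $\eta=1/100$.

We first map $Z$ to $B$, then fold the map so that its fibers become
connected. A family of paths $K$, which will give (2), is laid down at a
universal scale and is never disturbed.

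\step{Step 1: Embedding $B$.}
Let $T$ be the disjoint union of a copy of $B$ and of one interval for
each finite edge path in $B$, including those of length zero. Let
$q\colon T\to B$ be the natural map. Define $p\colon T\to Z$ by $\pi q$
on vertices and by arcs on edges. Lemma \ref{embed}, with a small
universal $r$, gives a map $g$ within $1/2$ of $p$, with universal
H\"older constant on edges, and a universal $\delta>0$ such that
\begin{equation}\label{separated}
d(g(x),g(x'))<\delta\ \Longrightarrow\ d_T(x,x')\le\eta .
\end{equation}
For (3), we have $g$ send the path of length zero at $b_i$ to $z_i$.

Let $K$ be the union of the images of the intervals. It is
$\delta/3$-thin, and at distance at least $\delta$ from the image of the
copy of $B$. For a vertex $w$ of that copy we call $h_w=g(w)$ the
\emph{hub} of $w$. Every point of $Z$ is within distance one of a hub.

\step{Step 2: Extending to $Z$.}
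Take a $2$-coloring as in Lemma \ref{rescale} at a small universal
scale. Its partition of unity maps $Z$ to a graph, the nerve, so that
the preimage $U_\nu$ of the open star of each vertex $\nu$ has diameter
at most $\delta/4$. We map the nerve to $B$ as follows. If
$d(g(x),U_\nu)\le\delta/4$ for some $x\in T$, choose such an $x$ and
send $\nu$ to $q(x)$. Otherwise send $\nu$ to a vertex of $B$ lying over
a point of $V$ within $\delta$ of $U_\nu$. Send edges to shortest paths.
Let $f\colon Z\to B$ be the composition.

In either case the image of $\nu$ is within one of a vertex $w$ such
that $\pi(w)$ is joined to $U_\nu$ by a path with universal H\"older
constant. Since $\pi$ is $k$-monotone, adjacent vertices of the nerve
have images a controlled distance apart. Consequently $f$ is Lipschitz
with controlled constant on balls of a universal radius, and for
$z\in V$ the point $f(z)$ is a controlled distance from $\pi^{-1}(z)$.
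Moreover
\begin{equation}\label{follows}
d(z,g(x))\le\delta/4\ \Longrightarrow\ d_B(f(z),q(x))\le\eta .
\end{equation}
Indeed, by \eqref{separated} each $\nu$ with $z\in U_\nu$ is sent into
the $\eta$-ball about $q(x)$, and this ball is convex.

\step{Step 3: Paths to the hubs.}
Choose a universal $c>0$ with $2A^2c\le\delta/4$. Consider the countably
many pairs $(z,w)$ where $z\in V$, $w$ is a vertex of $B$, and
$d_B(f(z),w)\le0.25$.

If $d(z,K)\ge c$, put $z^*=z$. Otherwise Lemma \ref{push}(1) joins $z$
to a point $z^*$ with $d(z^*,K)\ge c$, by a tame path along which $f$
varies by at most $2\eta$, by \eqref{follows}. By Lemma \ref{push}(2),
$z^*$ is joined to some hub $h_{w'}$ by a tame path at distance at least
$c/A$ from $K$. Lift the $f$-image of this path to the universal
covering tree $\tilde B$, starting within $0.27$ of a lift $\tilde w$ of
$w$. It ends within $\eta$ of a lift $\tilde w'$ of $w'$, at a
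controlled distance from $\tilde w$. Continue the path in $Z$ along the
image of the copy of $B$, following the projection of the geodesic from
$\tilde w'$ to $\tilde w$. We obtain a tame path from $z^*$ to $h_w$, at
distance at least $c/A$ from $K$. By \eqref{follows}, its lifted
$f$-image ends within $\eta$ of $\tilde w$.

Apply Lemma \ref{embed} to the disjoint union of these paths, with small
controlled values of $r$ and of the parameter called $\eta$ there. Call
the resulting tame paths \emph{lanes}, and let $\Lambda$ be their union.
We can arrange that, for a controlled $\delta'\le c/(4A)$:
\begin{itemize}
\item $f$ varies by at most $\eta$ on sets of diameter at most
$\delta'$;
\item distinct lanes are at least $\delta'$ apart, and
$d(\Lambda,K)\ge c/(2A)$;
\item each lane is so close to its original path that $f$ varies by at
most $\eta$ along an arc joining corresponding points;
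\item points of one lane which are less than $\delta'$ apart have lifted
$f$-values within $3\eta$.
\end{itemize}
The last property lets us extend the lift to a continuous lift
$\tilde f$ of $f$ on the $\delta'/3$-neighborhood of each lane, by
choosing the lift closest to the value at a nearby point of the lane. On
the neighborhood of the lane of $(z,w)$, define the \emph{depth} of $y$
to be $d(\tilde f(y),\tilde w)$. Depths are bounded by a controlled
constant $N\ge1$. The depth is at most $0.28$ at the start of a lane,
and at most $0.02$ at its end.

\step{Step 4: Folding.}
Put $s_2=\delta'/(10A^2)$ and $s_1=s_2/A$. Choose a controlled
$s_0<s_1$ and a nondecreasing function $u$, with controlled Lipschitz
constant, such that
\[
u=0.3\ \text{ on }[0,s_0],\qquad u=N\ \text{ on }[s_1,\infty),\qquad
u(2At)\le u(t)+\eta .
\]
For instance, $u$ can be linear in $\log t$ on $[s_0,s_1]$. For $y$ in
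the neighborhood of the lane of $(z,w)$, project $\tilde f(y)$ to the
closed ball of radius $u(d(y,\Lambda))$ about $\tilde w$, and let
$f'(y)$ be the image of this point in $B$. Elsewhere put $f'=f$.

Then $f'$ has a controlled modulus of continuity and is within $N$ of
$f$. It equals $f$ at distance at least $s_1$ from $\Lambda$, and in
particular within $c/(4A)$ of $K$. On the lane of $(z,w)$ it stays
within $0.3$ of $w$. Call $y$ \emph{fixed} if the projection does not
move $\tilde f(y)$, or if $y$ is outside all the neighborhoods. Both
ends of each lane are fixed. By Lemma \ref{push}(1), we can choose for
each vertex $w$ a fixed point $e_w\in V$ within $2As_2$ of $h_w$.

\medskip\noindent\emph{Claim. If $d_B(f'(y),w)\le0.2$, then $y$ is
joined to $e_w$ by a tame path along which $f'$ stays within $0.35$ of
$w$.}
\medskip

We need two observations.

(i) \emph{If two fixed points are joined by a tame path on which $f$ is
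within $0.3$ of $w$, then they are joined by a tame path on which $f'$
is within $0.33$ of $w$.} If an endpoint is at distance $t<s_2$ from
$\Lambda$, join it to a point at distance at least $s_2$ by Lemma
\ref{push}(1). Along this path the depth increases by at most $\eta$.
The distance to $\Lambda$ stays at least $t/A$, so $u$ decreases by at
most $\eta$. Hence $f'$ is within $2\eta$ of $f$ there. Now apply Lemma
\ref{push}(2), with $r=s_2$, to the extended path between the two new
endpoints. The result is at distance at least $s_1$ from $\Lambda$. So
$f'=f$ on it, and $f$ is within $0.32$ of $w$.

(ii) \emph{A point $y$ as in the Claim is joined to a fixed point by a
tame path along which $f'$ varies by at most $4\eta$.} Suppose $y$ is
not fixed, and let $t=d(y,\Lambda)<s_1$. The projection of $\tilde f(y)$
is at distance exactly $u(t)$ from the center of the ball. It is also
within $0.2$ of a vertex, so $u(t)\ne0.3$ and $t>s_0$. Take an arc from
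$y$ to the nearest point of the lane, and follow the lane to its end.
Push this path off $\Lambda$ by Lemma \ref{push}(2), with $r=t$. We get
a tame path starting at $y$ whose distance from the lane stays in
$[t/A,2At]$. Along it, $u$ stays within $\eta$ of $u(t)$.

The endpoint of this path has depth less than $0.3$, so is fixed. Stop
at the first fixed point. Until then $\tilde f$ stays outside the open
ball of radius $u(t)-\eta$. Since $\tilde B$ is a tree, the projection
of $\tilde f$ to the closure of this ball is constant. The lift of $f'$
stays within $2\eta$ of that constant, which proves (ii).

To prove the Claim, use (ii) to reach a fixed point $y'$ with
$d_B(f(y'),w)\le0.24$. Choose $z\in V$ so close to $y'$ that $f$ varies
by at most $\eta$ on an arc between them. Then $(z,w)$ has a lane. The
path from $y'$ through $z$ and $z^*$ to the start of this lane has $f$
within $0.3$ of $w$, so (i) applies to it. Next follow the lane. Finally
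apply (i) to a path from the end of the lane through $h_w$ to $e_w$.
This proves the Claim.

\step{Step 5: The map $\chi$.}
Put $c'=c/(8A)$. For a small controlled $\ep>0$, define
\[
\tau(z)=\max\Bigl\{\ep,\ \frac\kappa4\bigl(c'-d(z,K)\bigr)\Bigr\},
\qquad \rho'=\tau\rho .
\]
We have $\ep\le\tau\le1/2$, and $\tau$ is $\kappa/4$-Lipschitz for
$d_\rho$. Also $d_\rho(z,z')\min\{\rho(z),\rho(z')\}$ is at most twice
the original distance from $z$ to $z'$. It follows that $\rho'$ is a
scale. Distinct points $z,z'\in V$ are adjacent in $G_{\rho'}$ if their
distance is less than $\min\{\tau(z),\tau(z')\}$, and only if it is less
than three times this number.

Adjacent vertices of $G_{\rho'}$ have $f'$-values within $2\eta$. If
$\tau=\ep$ at one of them, this holds once $\ep$ is small. Otherwise
both are within $2c'$ of one point of $K$, where $f'=f$, and
\eqref{follows} applies.

Let $S_w$ be the set of vertices joined to $e_w$ by a path in
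$G_{\rho'}$ of length at most $F_0$ whose vertices have $f'$-values
within $0.4$ of $w$. The sets $S_w$ are disjoint, and each spans a
connected subgraph of diameter at most $2F_0$. Approximating the paths
of the Claim by chains in $V$, we can choose a controlled $F_0$ so that
$S_w$ contains every $z\in V$ with $d_B(f'(z),w)\le0.2$.

Every vertex is a controlled distance in $G_{\rho'}$ from some $e_w$.
For each vertex outside $\bigcup S_w$, choose a neighbor which is closer
to $\bigcup S_w$. Following these choices leads from any $z$ to some
$S_w$, and we set $\chi(z)=w$. The fibers of $\chi$ are connected and
have controlled intrinsic diameter.

We claim that
\begin{equation}\label{star}
d_B(f'(z),\chi(z))<0.8\qquad\text{for all }z\in V .
\end{equation}
This is clear on $\bigcup S_w$. Outside that set, $f'$ takes values more
than $0.2$ from every vertex. So along the chosen path from $z$, the
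value of $f'$ stays in the middle part of a single edge until the last
step. The last vertex lies in $S_w$ and has its value within $2\eta$ of
that edge, so $w$ is an endpoint of the edge. This proves \eqref{star}.

By \eqref{star}, adjacent vertices have $\chi$-images at distance less
than $2$. So $\chi$ is a map of graphs. Property (1) follows from
\eqref{star} and Step 2, since $f'$ is within $N$ of $f$.

For (2), take the image under $g$ of the interval corresponding to
$w_0,\dots,w_n$. It lies in $K$, and has universal H\"older constant on
each edge. Near $K$ the function $\tau$ has a universal lower bound.
Approximating by points of $V$ thus gives a path in $G_{\rho'}$ of
length at most $En$, with $E$ universal. By \eqref{follows}, its
$f'$-values are within $\eta$ of the given path in $B$, and the first
and last are within $\eta$ of $w_0$ and $w_n$. Now \eqref{star} gives
(2). The cases $n=0$ and $n=1$ show that $\chi$ is surjective on
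vertices and edges. Finally $f'(z_i)$ is within $\eta$ of $b_i$, which
gives (3).
\end{proof}

\section{The uniqueness theorem}\label{uniqueness}

By Propositions \ref{arcs} and \ref{dimension}, the Uniqueness Theorem
follows from the next statement.

\begin{theorem}\label{main}
Let $X$ and $X'$ be visual geodesic hyperbolic spaces whose boundaries
$Z$ and $Z'$ are separable and satisfy {\rm(Z1)} and {\rm(Z2)}. Let
$z_1,\dots,z_n\in Z$ be distinct, and let $z'_1,\dots,z'_n\in Z'$ be
distinct. Then there is a quasi-isometry $X\to X'$ taking each $z_i$ to
$z_i'$.
\end{theorem}

So does the Uniformization Theorem. Indeed, by Bonk--Schramm \cite{BS},
a complete bounded metric space with more than one point is the boundary
of a visual hyperbolic space, and quasi-isometries of such spaces induce
quasisymmetries of their boundaries.

\subsection{Cutting and copying}

\begin{lemma}\label{cut}
For any integer $m\ge1$, an $R$-monotone map $G\to H$ is the composition
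of a $(2R/m)$-monotone map $G\to H_1$ and a $2m$-monotone map $H_1\to H$.
\end{lemma}

\begin{proof}
In each fiber choose a rooted spanning tree of depth at most $R$. Put
$s=\lfloor R/m\rfloor+1$. Cut the tree by removing the edge from each
vertex of depth $s,2s,\dots$ to its parent. The remaining subtrees have
diameter at most $2(s-1)$, and a path from the root crosses fewer than
$m$ cuts. Let $H_1$ be the simplicial graph obtained from $G$ by
collapsing each subtree to a vertex.
\end{proof}

Rescale $Z$ and $Z'$ to have diameter one, and choose constants
$C,\theta$ that serve for both. Choose countable dense sets $V,V'$
containing the marked points. Let $E\ge1$ be an integer as in Theorem
\ref{realization}, and put $m=4E$ and $F=F(2m,C,\theta)$.

We will construct scales $\rho_j$ on $Z$ and $\rho'_j$ on $Z'$, graphs
$H_j$ with maps $H_{j+1}\to H_j$, and maps
\[
\chi_j\colon G_{\rho_j}\to H_j,\qquad \chi'_j\colon G_{\rho'_j}\to H_j ,
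\]
which are $R_j$-monotone and $R'_j$-monotone respectively and satisfy
$\chi_j(z_i)=\chi'_j(z'_i)$. To start, let $H_0$ be a point. Let
$\rho_0$ and $\rho'_0$ be constants so small that the marked points are
pairwise nonadjacent.

Suppose that $j$ is even. Put $\rho_{j+1}=\rho_j$, and use Lemma
\ref{cut} to factor $\chi_j$ as $\chi_{j+1}$ followed by a $2m$-monotone
map $H_{j+1}\to H_j$. Let $B$ be the fiber product of $G_{\rho'_j}$ and
$H_{j+1}$ over $H_j$. Its vertices are the pairs with the same image in
$H_j$, and distinct pairs are adjacent if in each coordinate they are
adjacent or equal. The projection $\pi\colon B\to G_{\rho'_j}$ is
$2m$-monotone, since its fibers are copies of the fibers of
$H_{j+1}\to H_j$ and every edge of $H_j$ lifts. In the same way, the
projection $B\to H_{j+1}$ is $R'_j$-monotone.

Apply Theorem \ref{realization} to $\pi$, with
$b_i=(z'_i,\chi_{j+1}(z_i))$. We get a scale $\rho'_{j+1}$ and a map
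$\chi\colon G_{\rho'_{j+1}}\to B$. Let $\chi'_{j+1}$ be its composition
with $B\to H_{j+1}$. Two points in a fiber of $\chi'_{j+1}$ have
$\chi$-images joined by a path of length at most $R'_j$ in a fiber of
$B\to H_{j+1}$. By Theorem \ref{realization}(2), the two points are
joined within their fiber by a path of length at most $ER'_j+2F$. So we
may take
\[
R_{j+1}=\frac{R_j}{2E},\qquad R'_{j+1}=ER'_j+2F .
\]
For $j$ odd, do the same with $Z$ and $Z'$ exchanged.

Over two steps, each of the two bounds $R$ is replaced by at most
$R/2+2F$. Hence \emph{the sequences $R_j$ and $R'_j$ are bounded}. The
construction also gives, for $Z$ and likewise for $Z'$:
\begin{itemize}
\item[(a)] $\rho_j/F\le\rho_{j+1}\le\rho_j$ and
$\rho_{j+2}\le\rho_j/2$.
\item[(b)] For each $z\in V$, the image of $\chi_{j+1}(z)$ in $H_j$ is
$\chi_j(\bar z)$ for some $\bar z$ within $F$ of $z$ in $G_{\rho_j}$.
\end{itemize}

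\subsection{Proof of the uniqueness theorem}
Let $\mathcal G$ be the disjoint union of the graphs $G_{\rho_j}$, with
an edge added from $(z,j)$ to $(z,j+1)$ for all $z$ and $j$. Let
$\mathcal H$ be the disjoint union of the graphs $H_j$, with an edge
added from each vertex of $H_{j+1}$ to its image in $H_j$.

The maps $\chi_j$ define a surjection on vertices
$\mathcal G\to\mathcal H$, which is Lipschitz by (b). Its fibers are
uniformly bounded. Adjacent vertices of $\mathcal H$ have preimages a
bounded distance apart, by surjectivity on edges and by (b). So this map
is a quasi-isometry.

Next map $\mathcal G$ to $X$ by
\[
(z,j)\mapsto z(-\log_a\rho_j(z)).
\]
By (a) and \eqref{rays} this map is coarsely Lipschitz, and it is
coarsely surjective since $X$ is visual. To see that it is a
quasi-isometry, it suffices to bound the distance between vertices
$(z,j)$ and $(y,l)$ whose images are a bounded distance apart. For such
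a pair, $\rho_j(z)$ and $\rho_l(y)$ are comparable, and $d(z,y)$ is at
most a bounded multiple of them. By (a) there is an $i\le j$, with $j-i$
bounded, such that either $i=0$ or $\rho_i(z)>2d(z,y)$. In both cases
$z$ and $y$ are a bounded distance apart in $G_{\rho_i}$, and
$\rho_i(y)$ is comparable to $\rho_i(z)$. So $\rho_i(y)$ is comparable
to $\rho_l(y)$, and $|i-l|$ is bounded by (a). This gives the required
bound.

Thus $X$ is quasi-isometric to $\mathcal H$, and so is $X'$ by the same
argument. The rays to $z_i$ and $z'_i$ correspond to the same sequence
$(\chi_j(z_i))_j$ in $\mathcal H$. This proves Theorem \ref{main}. \qed

\section{Teichm\"uller space}\label{teich}

We return to the five-punctured sphere $S$ and its pants graph $X$. The
graph is hyperbolic and visual, since $\MCG(S)$ acts on it coboundedly
and pseudo-Anosov maps act with positive translation length.

\subsection{Asymptotic dimension}
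Bell--Fujiwara \cite{BeF} used the Birman exact sequence to compute the
asymptotic dimension of mapping class groups in genus zero. For the
pants graph we must also understand the metric induced on the kernel.

\begin{proposition}\label{pants asdim}
$\asdim X\le2$.
\end{proposition}

\begin{proof}
Let $\Gamma$ be the pure mapping class group of $S$. Forgetting a
puncture gives an exact sequence $1\to\Pi\to\Gamma\to Q\to1$. Here $Q$
is the pure mapping class group of the four-punctured sphere, and the
free group $\Pi$ is its fundamental group, based at the forgotten
puncture. Conjugation by $\Gamma$ is the natural action on $\Pi$.

The group $\Gamma$ has finitely many orbits of edges in $X$, and each
vertex stabilizer is generated by two commuting Dehn twists. So $X$ is
quasi-isometric to the Cayley graph of $\Gamma$ for a generating set
$\Sigma$ which consists of finitely many elements together with all
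powers of finitely many twists. We include a free basis of $\Pi$ in
$\Sigma$, and write $|\cdot|$ for word length in $\Sigma$. The powers of
a fixed multitwist have bounded length, since they fix a vertex of $X$.

The action of $Q$ on the Farey graph gives a Lipschitz map from this
Cayley graph to the Farey graph. The latter is a quasi-tree, so it has
asymptotic dimension one. An element of $Q$ which moves the base vertex
a bounded distance is a product of boundedly many generators and powers
of twists from a finite list. Each of these lifts to an element of
$\Gamma$ of bounded length. So preimages of $R$-balls lie within a
distance, bounded in terms of $R$, of cosets of $\Pi$. By Theorem
\ref{hurewicz} it suffices to show that $\Pi$, with the metric given by
$|\cdot|$, has $\asdim\le1$.

For $w\in\Pi$ let $\|w\|$ be the maximum of $|v|$ over the prefixes $v$
of the reduced word for $w$. Then $\|vw\|\le\|v\|+\|w\|$. We claim that
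$\|sxs^{-1}\|$ is uniformly bounded for $s\in\Sigma$ and $x$ a basis
letter or its inverse. If $s$ is the $n$th power of the twist about a
curve $\beta$, then
\[
sxs^{-1}=c_0\,b^{\pm n}c_1\cdots b^{\pm n}c_l ,
\]
where $l$ and the $c_i$ do not depend on $n$, and $b$ is a loop freely
homotopic to $\beta$. Pushing a point along a simple loop is a
multitwist. So $|b^n|$ is bounded, and hence so is $\|b^n\|$. This
proves the claim.

Conjugating a reduced word letter by letter now gives
$\|sws^{-1}\|\le\|w\|+c$ for all $s\in\Sigma$ and $w\in\Pi$, with a
uniform $c$. Therefore $\|wxw^{-1}\|\le c|w|+1$ for every $w\in\Pi$ and
basis letter $x$. Choosing $x$ so that $wxw^{-1}$ is reduced, we get
$\|w\|\le c|w|+1$. Thus, given $r$, there is an $R$ such that any two
points of $\Pi$ at distance at most $r$ are joined in the Cayley tree of
$\Pi$ by a segment of diameter at most $R$, measured with $|\cdot|$.

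Root the tree at the identity and mark the root. Inductively, mark a
vertex if it is more than $3R$ from its last marked proper ancestor. The
\emph{generation} of a vertex is the number of marked vertices on the
path from the root to it, endpoints included. Color vertices by the
parity of their generation.

Let $v,w$ be at distance at most $r$. The segments from their last
common ancestor to $v$ and to $w$ each contain at most one mark. So if
$v$ and $w$ have the same color, they have the same generation $j$, and
for $j>1$ they have the same marked ancestor of generation $j-1$. A
monochromatic $r$-chain therefore stays within $6R+1$ of a single
vertex.
\end{proof}

\subsection{Room}
Fix a vertex $P=\{\alpha,\beta\}$ of $X$. Let $h_\alpha$ and $h_\beta$ be
the half twists in the disks bounded by $\alpha$ and $\beta$. They
commute, and they fix $\FF_\alpha$ and $\FF_\beta$ pointwise,
respectively. Let $\iota$ be an involution which exchanges $\alpha$ and
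$\beta$. The stabilizer of $P$ in $\MCG(S)$ is
$\langle h_\alpha,h_\beta\rangle\rtimes\langle\iota\rangle$.

Choose a mapping class $\phi$ supported in $Y_\alpha$ which exchanges
$P$ with an adjacent vertex of $\FF_\alpha$. It commutes with
$h_\alpha$. Every oriented edge of $X$ is a translate of $(P,\phi P)$.

We first find two model paths. The use of paths of laminations in
general position follows Gabai \cite{Ga}.

\begin{lemma}\label{model}
There is a constant $C_1$ such that for every $m$ there are a vertex
$w\in\FF_\beta$, an edge path $\sigma_1$ from $w$ to $\iota w$, and an
edge path $\sigma_2$ from $w$ to $\phi w$, with the following
properties. Both paths stay at distance at least $m$ from $P$, and
$\pi_\alpha(\sigma_2)$ stays within $C_1$ of $P$.
\end{lemma}

\begin{proof}
The space $\PML(S)$ is a piecewise linear $3$-sphere. The multicurves
lie on countably many piecewise linear arcs, one for each vertex of $X$.
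The laminations that do not cross $\alpha$ form a disk, whose complement
is connected. Fix a minimal lamination $\lambda$ filling $Y_\beta$. Both
$\lambda$ and $\phi\lambda$ cross $\alpha$. By general position there
are paths $\ell_1$ from $\lambda$ to $\iota\lambda$, and $\ell_2$ from
$\lambda$ to $\phi\lambda$, which contain no multicurves, and such that
every lamination of $\ell_2$ crosses $\alpha$.

A lamination crossing $\alpha$ contains an essential arc of $Y_\alpha$,
and all nearby curves contain a parallel arc. By compactness, the curves
in some neighborhood of $\ell_2$ have bounded projection to
$\CC(Y_\alpha)$. This neighborhood is independent of $m$.

Now fix $m$. By (P3) and (P2), each point of $\ell_1\cup\ell_2$ has a
neighborhood with the following property. If two vertices of $X$ contain
curves in that neighborhood, then a hierarchy path between them projects
far from $\pi_W(P)$ in some $\CC(W)$, so far that it stays at distance
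at least $m$ from $P$. Cover $\ell_1$ and $\ell_2$ by finite chains of
such neighborhoods. Choose a curve in $Y_\beta$ very close to $\lambda$,
and let $w$ consist of this curve and $\beta$. Choose curves in the
overlaps of consecutive neighborhoods, complete them to vertices of $X$,
and join these by hierarchy paths, beginning at $w$ and ending at
$\iota w$ or $\phi w$. For $\ell_2$ we use only curves in the
neighborhood of the previous paragraph. Then (P2) bounds
$\pi_\alpha(\sigma_2)$ independently of $m$.
\end{proof}

\begin{lemma}\label{shield}
There is a constant $C_0$, independent of $m$, such that the following
holds for each vertex $e$ of $X$. If $i$ and $j$ are both sufficiently
large, then $(e\cdot y)_P\le C_0$ for every vertex $y$ of
$h_\alpha^ih_\beta^j\sigma_1$ and of $h_\alpha^i\sigma_2$.
\end{lemma}

\begin{proof}
Choose markings over $e$ and over the finitely many vertices of
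$\sigma_1$ and $\sigma_2$, and translate the latter along with the
paths. For large $i$, the markings over $e$ and $y$ are far apart in the
annular complex of $\alpha$, whatever $j$ is. By (P2), a uniform
quasi-geodesic from $e$ to $y$ passes near $\pi_\alpha(y)$. If
$y\in h_\alpha^i\sigma_2$, this point is within $C_1$ of $P$. If
$y\in h_\alpha^ih_\beta^j\sigma_1$ and $j$ is also large, the
quasi-geodesic passes near $\pi_\beta(y)$ as well. By (P1), one of these
two points is near $P$. In both cases the Morse lemma bounds
$(e\cdot y)_P$.
\end{proof}

\begin{proposition}\label{pants roomy}
The graph $X$ is roomy.
\end{proposition}

\begin{proof}
Given $m$, take $w,\sigma_1,\sigma_2$ from Lemma \ref{model}. Let
$(x_t)$ be an edge path, and choose mapping classes $g_t$ with
$g_tP=x_t$ and $g_t\phi P=x_{t+1}$. For integers $N_t$ to be chosen, we
connect the paths $g_th_\alpha^{N_t}\sigma_2$ to each other.

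Fix $t$ and put $g=g_{t-1}\phi$, so that $gP=x_t$. The path with index
$t-1$ ends at $gh_\alpha^{N_{t-1}}w$. The element $g^{-1}g_t$ fixes $P$,
so it equals $h_\alpha^ih_\beta^j\iota$ or $h_\alpha^ih_\beta^j$ for
some $i,j$. Since $h_\beta w=w$ and $h_\alpha\iota w=\iota w$, the path
with index $t$ starts at
\[
gh_\beta^{j+N_t}\iota w\qquad\text{or}\qquad gh_\alpha^{i+N_t}w ,
\]
respectively. For any integers $k$ and $l$, the path
$gh_\alpha^kh_\beta^l\sigma_1$ runs from $gh_\alpha^kw$ to
$gh_\beta^l\iota w$. In the first case we connect by
$gh_\alpha^{N_{t-1}}h_\beta^{j+N_t}\sigma_1$. In the second we use
$gh_\alpha^{N_{t-1}}h_\beta^l\sigma_1$ followed by the reverse of
$gh_\alpha^{i+N_t}h_\beta^l\sigma_1$, for a large $l$.

Let $p_t$ be this connecting path followed by
$g_th_\alpha^{N_t}\sigma_2$. Its length is bounded in terms of $m$, and
it stays at distance at least $m$ from $x_t$. By Lemma \ref{shield}, the
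condition involving $E_t$ holds once $N_{t-1}$, $N_t$ and $l$ are large.
Each $N_t$ is subject to only finitely many lower bounds, so all the
conditions can be met.
\end{proof}

The Flexibility Theorem now follows from the Uniqueness Theorem,
Propositions \ref{pants asdim} and \ref{pants roomy}, and Brock's
quasi-isometry. For its last sentence, note that the boundary is
uncountable, while the groups of mapping classes are countable.

\subsection{Buildings}
For the Model Theorem it remains to check that the $1$-skeleton of
$\Delta_p$ is roomy and has asymptotic dimension at most two. The
building is CAT$(-1)$. Its asymptotic dimension equals that of an
apartment, by Dymara--Schick \cite{DS}, and so is two.

The right-angled Artin group of the $p$-cycle acts simply transitively
on the chambers of $\Delta_p$ (see \cite{Da}). Its generators fix the
sides of a base chamber. Extend it by the dihedral group of that
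chamber. The resulting group is transitive on oriented edges.

Let $P$ be a vertex of the base chamber, and let $h_\alpha,h_\beta$ be
the generators fixing the two sides at $P$. Let $\FF_\alpha,\FF_\beta$
be the walls through these sides. They are convex trees, fixed pointwise
by $h_\alpha$ and $h_\beta$ respectively. Let $\iota$ be the reflection
of the chamber fixing $P$, and $\phi$ the reflection reversing the side
in $\FF_\alpha$. These elements have all the algebraic properties used
in the proof of Proposition \ref{pants roomy}. So we need only the
analogues of Lemmas \ref{model} and \ref{shield}, with $\pi_\alpha$ and
$\pi_\beta$ now denoting nearest point projections to the walls.

Take an apartment through the base chamber which is invariant under the
dihedral group. In it, let $w$ be a distant vertex on the ray from $P$
along the side in $\FF_\beta$. Take $\sigma_1$ far out in the quadrant
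at $P$ that contains the chamber. Take $\sigma_2$ far out in the region
that contains the chamber and is bounded by $\FF_\beta$, $\FF_\alpha$
and $\phi\FF_\beta$. Then $\pi_\alpha(\sigma_2)$ lies in a side of the
chamber, which gives Lemma \ref{model}.

Property (P1) holds in the quadrant, by plane hyperbolic geometry, and
hence in its translates by $\langle h_\alpha,h_\beta\rangle$. The group
$\langle h_\alpha\rangle$ permutes the components of
$\Delta_p\setminus\FF_\alpha$ freely, and $h_\beta$ preserves each of
them. So for $i$ large, the geodesic from $e$ to a point $y$ of
$h_\alpha^ih_\beta^j\sigma_1$ or $h_\alpha^i\sigma_2$ meets
$\FF_\alpha$. By convexity and hyperbolicity it passes near
$\pi_\alpha(y)$. The same holds for $\beta$, and Lemma \ref{shield}
follows as before. Thus the $1$-skeleton of $\Delta_p$ is roomy, and the
Uniqueness Theorem gives the Model Theorem. \qed

\begin{thebibliography}{99}

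\bibitem{Be} J. Behrstock, \emph{Asymptotic geometry of the mapping
class group and Teichm\"uller space}, Geom. Topol. 10 (2006).

\bibitem{BKMM} J. Behrstock, B. Kleiner, Y. Minsky and L. Mosher,
\emph{Geometry and rigidity of mapping class groups}, Geom. Topol. 16
(2012).

\bibitem{BM} J. Behrstock and Y. Minsky, \emph{Dimension and rank for
mapping class groups}, Ann. of Math. 167 (2008).

\bibitem{BD} G. Bell and A. Dranishnikov, \emph{A Hurewicz-type theorem
for asymptotic dimension and applications to geometric group theory},
Trans. Amer. Math. Soc. 358 (2006).

\bibitem{BeF} G. Bell and K. Fujiwara, \emph{The asymptotic dimension of
a curve graph is finite}, J. Lond. Math. Soc. 77 (2008).

\bibitem{BoM} M. Bonk and D. Meyer, \emph{Uniformly branching trees},
Trans. Amer. Math. Soc. 375 (2022).

\bibitem{BS} M. Bonk and O. Schramm, \emph{Embeddings of Gromov
hyperbolic spaces}, Geom. Funct. Anal. 10 (2000).

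\bibitem{BP} M. Bourdon and H. Pajot, \emph{Rigidity of quasi-isometries
for some hyperbolic buildings}, Comment. Math. Helv. 75 (2000).

\bibitem{BoT} B. Bowditch, \emph{Large-scale rank and rigidity of the
Teichm\"uller metric}, J. Topol. 9 (2016).

\bibitem{BoWP} B. Bowditch, \emph{Large-scale rank and rigidity of the
Weil--Petersson metric}, Groups Geom. Dyn. 14 (2020).

\bibitem{Br} J. Brock, \emph{The Weil--Petersson metric and volumes of
3-dimensional hyperbolic convex cores}, J. Amer. Math. Soc. 16 (2003).

\bibitem{BrF} J. Brock and B. Farb, \emph{Curvature and rank of
Teichm\"uller space}, Amer. J. Math. 128 (2006).

\bibitem{BuS} S. Buyalo and V. Schroeder, \emph{Elements of asymptotic
geometry}, European Mathematical Society, 2007.

\bibitem{Da} M. Davis, \emph{Buildings are CAT(0)}, in: Geometry and
cohomology in group theory, Cambridge Univ. Press, 1998.

\bibitem{DS} J. Dymara and T. Schick, \emph{Buildings have finite
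asymptotic dimension}, Russ. J. Math. Phys. 16 (2009).

\bibitem{EMR} A. Eskin, H. Masur and K. Rafi, \emph{Rigidity of
Teichm\"uller space}, Geom. Topol. 22 (2018).

\bibitem{Ga} D. Gabai, \emph{Almost filling laminations and the
connectivity of ending lamination space}, Geom. Topol. 13 (2009).

\bibitem{GO} F. Gehring and B. Osgood, \emph{Uniform domains and the
quasi-hyperbolic metric}, J. Analyse Math. 36 (1979).

\bibitem{Ham} U. Hamenst\"adt, \emph{Geometry of the mapping class
groups III: Quasi-isometric rigidity}, arXiv:math/0512429.

\bibitem{HamB} U. Hamenst\"adt, \emph{Train tracks and the Gromov
boundary of the complex of curves}, in: Spaces of Kleinian groups,
Cambridge Univ. Press, 2006.

\bibitem{HP} S. Hensel and P. Przytycki, \emph{The ending lamination
space of the five-punctured sphere is the N\"obeling curve}, J. Lond.
Math. Soc. 84 (2011).

\bibitem{KLT} K. Kawamura, M. Levin and E. Tymchatyn, \emph{A
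characterization of 1-dimensional N\"obeling spaces}, Topology Proc. 22
(1997).

\bibitem{Kl} E. Klarreich, \emph{The boundary at infinity of the curve
complex and the relative Teichm\"uller space}, Groups Geom. Dyn. 16
(2022).

\bibitem{Mar} D. Margalit, \emph{Automorphisms of the pants complex},
Duke Math. J. 121 (2004).

\bibitem{MM} H. Masur and Y. Minsky, \emph{Geometry of the complex of
curves II: Hierarchical structure}, Geom. Funct. Anal. 10 (2000).

\bibitem{PS} A. Panagiotopoulos and S. Solecki, \emph{A combinatorial
model for the Menger curve}, J. Topol. Anal. 14 (2022).

\bibitem{RS} K. Rafi and S. Schleimer, \emph{Curve complexes are rigid},
Duke Math. J. 158 (2011).

\bibitem{TV} P. Tukia and J. V\"ais\"al\"a, \emph{Quasisymmetric
embeddings of metric spaces}, Ann. Acad. Sci. Fenn. Ser. A I Math. 5
(1980).

\bibitem{Xie} X. Xie, \emph{Quasi-isometric rigidity of Fuchsian
buildings}, Topology 45 (2006).

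\end{thebibliography}

\end{document}
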